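\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

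\title[Planes in four space and a power saving]{Planes in four space and their CM points: a power saving for almost all discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aka, Einsiedler and Wieser conjectured that the rational planes of discriminant $D$ in four-space equidistribute jointly with four associated CM points. We prove this with error $O(D^{-\delta})$ for almost all $D$ in every interval $[X,X+X^{1/2+\eps}]$. We obtain the same result for the conjecture of Aka, Einsiedler and Shapira on integer points on the sphere and their orthogonal lattices. We also prove Duke's theorem in every degree, with a power saving, for almost all totally real monic polynomials. No splitting conditions or hypotheses on zeros of $L$-functions are needed.
\end{abstract}
\maketitle

\section{Introduction}

A rational plane $L\subset\R^4$ carries the lattice $L(\Z)=L\cap\Z^4$, whose Gram determinant is called the discriminant of $L$. The set $\cR_D$ of planes of discriminant $D$ is finite, and it is non-empty exactly when $D$ lies in
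\[
\mathbb D=\{D\geq1: D\not\equiv 0,7,12,15 \bmod 16\}.
\]
The \emph{shape} $[\Lambda]$ of a Euclidean lattice of rank two is its similarity class, a point of $\cX_2=\PGL_2(\Z)\backslash\mathbb H^2$.

Two shapes attached to $L\in\cR_D$ are $[L(\Z)]$ and $[L^\perp(\Z)]$. Two more come from the Klein map. Identify $\R^4$ with the quaternions and $\R^3$ with the pure quaternions. There are vectors $a_1,a_2\in\Z^3$ of length $\sqrt D$, unique up to a common sign, with $L=\{x:a_1x=xa_2\}$. Put $\Lambda_a=a^\perp\cap\Z^3$ and
\[
\mathcal J_D=\big\{\big(L,[L(\Z)],[L^\perp(\Z)],[\Lambda_{a_1}],[\Lambda_{a_2}]\big):L\in\cR_D\big\}\subset\Gr_{2,4}(\R)\times\cX_2^4 .
\]
Each space in this paper has a natural Riemannian metric and a uniform probability measure $\vol$. For a probability measure $\mu$ we set
\[
\Delta(\mu)=\sup\Big\{\Big|\int F\,d\mu-\int F\,d\vol\Big| : |F|\le1,\ F\text{ is $1$-Lipschitz}\Big\}.
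\]
A finite set is identified with its normalized counting measure.

\begin{conjecture}[Aka, Einsiedler and Wieser \cite{AEW}]\label{conj}
We have $\Delta(\mathcal J_D)\to0$ as $D\to\infty$ in $\mathbb D$.
\end{conjecture}

Our main result gives a polynomial rate outside a polynomially sparse set.

\begin{theorem}[Power saving in short intervals]\label{thm:main}
For every $\theta\in(\frac12,1]$ there is $\delta>0$ such that, for $X\ge2$ and $X^\theta\le Y\le X$,
\[
\sum_{D\in\mathbb D\cap[X,X+Y]}\Delta(\mathcal J_D)\ll_\theta YX^{-\delta}.
\]
In particular, $\Delta(\mathcal J_D)\le D^{-\delta/2}$ for all but $O(YX^{-\delta/2})$ of these $D$.
\end{theorem}

Conjecture \ref{conj} contains a version of the conjecture of Aka, Einsiedler and Shapira \cite{AES}. The latter concerns, for $D\not\equiv0,4,7\bmod 8$, the sets
\[
\mathcal A_D=\{(a/\sqrt D,[\Lambda_a]):a\in\Z^3\text{ primitive},\ |a|^2=D\}\subset\mathbb S^2\times\cX_2 .
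\]

\begin{theorem}[Orthogonal lattices]\label{thm:aes}
Theorem \ref{thm:main} also holds for the sets $\mathcal A_D$, with $D$ running over the integers in $[X,X+Y]$ that are not $0,4,7\bmod 8$.
\end{theorem}

The method is not tied to quadratic fields. Let $\mathcal L_d$ be the space of lattices in $\R^d$ up to homothety. Let $Q\in\Z[t]$ be monic and irreducible of degree $d$, with real roots $\lambda_1<\dots<\lambda_d$. The lattices stable under $\operatorname{diag}(\lambda_1,\dots,\lambda_d)$ form a finite union of compact orbits of the diagonal group. Let $\mu_Q$ be the invariant probability measure on this union that weights each orbit by its volume. If $\Z[t]/(Q)$ is a maximal order, this is the packet of its field of fractions in the sense of \cite{ELMVcubic}.

\begin{theorem}[Duke's theorem in every degree]\label{thm:degree}
For every $d\ge2$ there is $\delta>0$ with the following property. Let $\mathcal K$ be a compact set of monic real polynomials of degree $d$ with $d$ distinct real roots. Let $\mathcal F_T$ be the set of irreducible $Q\in\Z[t]$ with $T^{-d}Q(Tt)\in\mathcal K$. Then
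\[
\sum_{Q\in\mathcal F_T}\Delta(\mu_Q)\ll_{\mathcal K} T^{d(d+1)/2-\delta}.
\]
\end{theorem}

If $\mathcal K$ has non-empty interior then $|\mathcal F_T|\asymp T^{d(d+1)/2}$, so this is again a power saving for almost all packets.

The results of \cite{AES,AEW} assume that two fixed primes split, and they rest on the joinings theorem of Einsiedler and Lindenstrauss \cite{EL}, which gives no rate. See \cite{AAW} for other quaternary forms. Polynomial rates for the \emph{union} of the sets $\cR_D$, $D\le X$, are due to Maass \cite{Maass}, Schmidt \cite{Schmidt}, and Horesh and Karasik \cite{HK}. They do not involve $[\Lambda_{a_1}]$ and $[\Lambda_{a_2}]$, and they allow cancellation between different $D$. An effective result for individual $D$, again without these two shapes, is announced in \cite{AEW}.

For $\mathcal A_D$ with $D$ square-free, Blomer, Brumley and Radziwi\l\l\ \cite{BBR} prove equidistribution under a zero-free hypothesis, which follows from the half-plane in \cite{O1}. Their saving is at best a power of $\log\log D$. In a closely related problem Blomer and Brumley \cite{BB} save a power of $\log D$ under the generalized Riemann hypothesis. Kim's proof of the mixing conjecture \cite{Kim} is qualitative. In the setting of Theorem \ref{thm:degree}, Duke \cite{Duke} has a power saving for $d=2$, while the results in degree three \cite{ELMVcubic} and in higher degree \cite{O2,O3} are qualitative. We know of no earlier power saving on a set of positive density in Theorems \ref{thm:main} and \ref{thm:aes}, or in Theorem \ref{thm:degree} for $d\geq3$.

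\begin{remark}[What is not proved]
The natural goal is a power saving for \emph{every} discriminant, and we fall short of it. Our argument says nothing about a prescribed $D$ or $Q$. The exponents are effective but small. The implied constants are ineffective only through the Brauer--Siegel bound.
\end{remark}

\begin{remark}[The method]
Each packet is invariant under translation by split primes, as in Linnik's method \cite{EMV}. Following Venkatesh \cite{Ven}, we average a test function over these translations and apply the Cauchy--Schwarz inequality. For one $D$ the resulting expression is as hard as the original one. But it is non-negative, so we may sum it over $D$. The sum is a lattice point count with congruence conditions, and its main term is a Hecke correlation. The threefold use of Cauchy--Schwarz for planes is the box norm argument of Gowers \cite{Gowers}.
\end{remark}

\subsection{Outline of the paper}
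\begin{itemize}
\item In Section \ref{sec:klein} we describe how split primes move a plane and its CM points.
\item In Section \ref{sec:product} we state a version of Theorems \ref{thm:main} and \ref{thm:aes} for product functions (Theorem \ref{thm:product}) and deduce both theorems from it.
\item In Section \ref{sec:count} we count bases in thin shells and collect bounds for Hecke operators.
\item In Section \ref{sec:proof} we prove Theorem \ref{thm:product}.
\item In Section \ref{sec:degree} we prove Theorem \ref{thm:degree}.
\end{itemize}
Throughout, $\E$ denotes an average over a finite set, and $\eps>0$ is arbitrarily small and may change from line to line.

\section{The Klein map and split primes}\label{sec:klein}

\subsection{Hamiltonian quaternions}
Let $\cO=\Z^4$ be the Lipschitz order, and let $\cS_D=\{a\in\Z^3:|a|^2=D\}$. For non-zero pure quaternions of equal length put $L(a_1,a_2)=\{x:a_1x=xa_2\}$. Let $\cR_D^+$ be the set of pairs of pure quaternions of length $\sqrt D$ with $L(a_1,a_2)\in\cR_D$. We use the following facts from \cite[\S2]{AEW}.
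\begin{itemize}
\item The map $(a_1,a_2)\mapsto L(a_1,a_2)$ is an equivariant double cover $\mathbb S^2\times\mathbb S^2\to\Gr_{2,4}(\R)$ with fibres $\pm(a_1,a_2)$. Moreover $L(a_1,a_2)^\perp=L(a_1,-a_2)$.
\item We have $\cR_D^+\subset\cS_D\times\cS_D$, and $\cR_D^+$ is invariant under $a_2\mapsto-a_2$.
\item We have $|\cS_D|\ll D^{1/2+\eps}$, and $|\cR_D^+|\gg D^{1-\eps}$ for $D\in\mathbb D$. If $D\not\equiv0,4,7\bmod8$, then $\cS_D$ contains $\gg D^{1/2-\eps}$ primitive vectors.
\end{itemize}
Quaternion conjugation maps $L(a_1,a_2)$ to $L(a_2,a_1)$, so $\cR_D^+$ is also invariant under exchanging $a_1$ and $a_2$.

\subsection{Binary lattices}
A \emph{binary lattice} of discriminant $D$ is an integral lattice $\Lambda$ of Gram determinant $D$ in a Euclidean plane, together with one of the two skew-adjoint maps $J$ with $J^2=-D$. An ordered basis $w=(w_1,w_2)$ singles out one of these maps. Its matrix in that basis is
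\begin{equation}\label{eq:J}
J_w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\big(\langle w_i,w_j\rangle\big)_{i,j}.
\end{equation}
In particular $J\Lambda\subset\Lambda$. The bases that give a prescribed $J$ form one $\SL_2(\Z)$-orbit.

A \emph{split prime} for $D$ is a pair $\fp=(p,\nu)$, where $p\equiv1\bmod4$ is prime and $\nu\in\mathbb F_p^\times$ satisfies $\nu^2=-D$. We write $\bar\fp=(p,-\nu)$, and we let $\tilde\nu\in\Z_p$ be the square root of $-D$ lifting $\nu$. Then $\Lambda\otimes\Z_p=\Z_pe_+\oplus\Z_pe_-$ with $Je_\pm=\pm\tilde\nu e_\pm$. The vectors $e_\pm$ are isotropic because $J$ is skew. For $j=1,2$ put
\[
\Lambda[\fp^j]=\{x\in\Lambda:Jx\equiv\tilde\nu x\bmod p^j\Lambda\}.
\]
Its completion at $p$ is $\Z_pe_+\oplus p^j\Z_pe_-$, so $\Lambda/\Lambda[\fp^j]$ is cyclic of order $p^j$. Hence $\tau_\fp\Lambda=p^{-1/2}\Lambda[\fp]$, with the same $J$, is a binary lattice of discriminant $D$, and
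\[
\tau_{\bar\fp}\tau_\fp\Lambda=\Lambda,\qquad \tau_\fp^2\Lambda=p^{-1}\Lambda[\fp^2].
\]
Composing these operations at different primes gives, up to scaling, the intersection of the corresponding sublattices.

For $(a_1,a_2)\in\cR_D^+$, left multiplication by $a_1$ preserves $L=L(a_1,a_2)$ and $L^\perp$. It makes $\Lambda=L(\Z)$ and $\Lambda^\perp=L^\perp(\Z)$ into binary lattices of discriminant $D$.

\subsection{The action of a split prime}
Let $p\equiv1\bmod4$. Since $\cO/p\cO\cong\operatorname{Mat}_2(\mathbb F_p)$, there are $p+1$ right ideals of index $p^2$ containing $p\cO$. By Jacobi's theorem $\cO$ has $8(p+1)$ elements of norm $p$, and each has exactly one odd coordinate. As $\cO$ has $8$ units, each of these ideals is $\pi\cO$ for an element $\pi\equiv1\bmod2\cO$ of norm $p$, which is unique up to sign. We call such $\pi$ \emph{primary}.

Let $a\in\cS_D$ and let $\fp=(p,\nu)$ be split. Modulo $p$ the element $a$ has eigenvalues $\pm\nu$, so
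\begin{equation}\label{eq:pi}
\{x\in\cO:ax\equiv\nu x\bmod p\cO\}=\pi\cO
\end{equation}
for a primary $\pi$. We define $t_\fp a=\pi^{-1}a\pi$.

\begin{proposition}[Motion of the CM points]\label{prop:motion}
Let $\fp$ be a split prime for $D$.
\begin{enumerate}
\item[(i)] The map $t_\fp$ is a permutation of $\cS_D$.
\item[(ii)] The maps $\mathsf A_\fp(a_1,a_2)=(t_\fp a_1,a_2)$ and $\mathsf B_\fp(a_1,a_2)=(a_1,t_{\bar\fp}a_2)$ are permutations of $\cR_D^+$. Up to isomorphism, $\mathsf A_\fp$ replaces $(\Lambda,\Lambda^\perp)$ by $(\tau_\fp\Lambda,\tau_\fp\Lambda^\perp)$, and $\mathsf B_\fp$ replaces it by $(\tau_\fp\Lambda,\tau_{\bar\fp}\Lambda^\perp)$.
\item[(iii)] If $a\in\cS_D$ is primitive, then so is $t_\fp a$, and $[\Lambda_{t_\fp a}]=[\tau_\fp^2\Lambda_a]$. Here $J$ acts on $\Lambda_a$ by $x\mapsto a\times x$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The ideal \eqref{eq:pi} is stable under left multiplication by $a$, so $a'=t_\fp a$ is integral. Conjugating the congruence $a\pi\equiv\nu\pi$ gives $a'\bar\pi=\bar\pi a\equiv-\nu\bar\pi$. Thus $\bar\pi$ is the primary element attached to $a'$ and $\bar\fp$, and $t_{\bar\fp}a'=a$.

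(ii) Let $\pi$ be attached to $a_1$ and $\fp$. The plane of $\mathsf A_\fp(a_1,a_2)$ is $\pi^{-1}L$. As $p\cO\cap L=p\Lambda$, its lattice is
\[
\pi^{-1}(L\cap\pi\cO)=\pi^{-1}\Lambda[\fp].
\]
Left multiplication by $\pi^{-1}$ scales lengths by $p^{-1/2}$ and intertwines $a_1$ with $t_\fp a_1$. So this lattice is isomorphic to $\tau_\fp\Lambda$, and in particular it has discriminant $D$. The same computation applies to $L^\perp$.

For $\mathsf B_\fp$, note that $\overline{a_1x}=-a_2\bar x$ for $x\in L$, while $\overline{a_1x}=a_2\bar x$ for $x\in L^\perp$. So exchanging $a_1$ and $a_2$ changes the sign of $J$ on $\Lambda$ and leaves $\Lambda^\perp$ unchanged. The claim follows because $\mathsf B_\fp$ is the conjugate of $\mathsf A_{\bar\fp}$ by this exchange.

(iii) The plane $L(a,a)$ is $\R+\R a$. Hence $(a,a)\in\cR_D^+$ if and only if $a$ is primitive, and then $\Lambda^\perp=\Lambda_a$. Now apply (ii) to $\mathsf A_\fp\mathsf B_{\bar\fp}(a,a)=(t_\fp a,t_\fp a)$.
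\end{proof}

\subsection{The cusp}
The \emph{height} $\hgt(\Lambda)$ of a rank two lattice is its covolume divided by the squared length of a shortest non-zero vector. This is the imaginary part of $[\Lambda]$ in the standard fundamental domain.

\begin{lemma}[Non-escape of mass]\label{lem:cusp}
Let $H\ge1$. There are $\ll D^{1/2+\eps}/H$ vectors $a\in\cS_D$ with $\hgt(\Lambda_a)>H$. There are $\ll D^{1+\eps}/H$ elements of $\cR_D^+$ with $\hgt(\Lambda)>H$.
\end{lemma}

\begin{proof}
We use the bound of Venkov and Pall \cite[Prop.~3.4]{ELMVduke}. A non-degenerate integral binary form with coefficients of size at most $N$ has $\ll fN^\eps$ representations by $x^2+y^2+z^2$, where $f^2$ is the largest square dividing all its coefficients. Let $f(m)$ be the largest $f$ with $f^2\mid D$ and $f\mid m$. Then
\begin{equation}\label{eq:fm}
\sum_{m\le\sqrt D/H}f(m)\le\sum_{f^2\mid D}\sqrt D/H\ll D^{1/2+\eps}/H .
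\end{equation}
We may assume $H\le\sqrt D$, since otherwise both sets are empty.

If $\hgt(\Lambda_a)>H$, there is $x\in\Lambda_a$ with $0<m=|x|^2\le\sqrt D/H$. For given $m$ there are $\ll f(m)D^\eps$ pairs $(a,x)$. This and \eqref{eq:fm} give the first claim.

For the second, take $x\in\Lambda$ with $0<m=|x|^2\le\sqrt D/H$. Put $u=x\ii\bar x\in\Z^3$ and $s=\langle a_2,\ii\rangle$. Since $a_1=xa_2x^{-1}$, we have $|u|^2=m^2$ and $\langle a_1,u\rangle=ms$. The case $s^2=D$ accounts for at most $2|\cS_D|$ elements of $\cR_D^+$. For given $m$ and each of the $O(\sqrt D)$ other values of $s$, there are $\ll f(m)D^\eps$ pairs $(a_1,u)$. If $x$ and $x'$ give the same $u$, then $\bar xx'$ is a Gaussian integer of norm $m^2$. So $u$ determines $x$ up to $O(m^\eps)$ choices. Finally $a_1$ and $x$ determine $a_2$, and we conclude by \eqref{eq:fm}.
\end{proof}

\section{The formulation with product functions}\label{sec:product}

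\subsection{Statement}
We call a real function $f$ on $\mathbb S^2$ or $\mathbb H^2$ \emph{$M$-smooth} if $|f|\le1$ and $|\nabla^jf|\le C_jM^j$ for all $j\ge1$. Here $(C_j)$ is a fixed sequence, large enough for the kernels used below. This property is preserved by isometries. Functions on $\cX_2$ are regarded as functions on $\mathbb H^2$, and we write $f(\Lambda)$ for $f([\Lambda])$.

Given $h_1,h_2$ on $\mathbb S^2$ and $f_1,\dots,f_4$ on $\cX_2$, we define a function on $\cR_D^+$ by
\[
F=f_1(\Lambda)f_2(\Lambda^\perp)U_1(a_1)U_2(a_2),\qquad U_i(a)=h_i(a/|a|)f_{i+2}(\Lambda_a).
\]

\begin{theorem}[Product functions]\label{thm:product}
For $\theta\in(\frac12,1]$ there is $\kappa>0$ with the following property. Let $X^\theta\le Y\le X$ and $M=X^\kappa$. Suppose that the six functions are $M$-smooth and that either
\begin{enumerate}
\item[(a)] $f_1$ or $f_2$ has mean zero, or
\item[(b)] $f_1=f_2=1$ and one of the other four functions has mean zero.
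\end{enumerate}
Then
\[
\sum_{D\in\mathbb D\cap[X,X+Y]}\big|\E_{\cR_D^+}F\big|\ll_\theta YM^{-1/17}.
\]
If $h_1$ or $f_3$ has mean zero, the same bound holds for the averages of $U_1$ over the primitive vectors of $\cS_D$, summed over $D\not\equiv0,4,7\bmod8$ in $[X,X+Y]$.
\end{theorem}

\subsection{Proof of the main theorem from this version}
We use a standard smoothing inequality. Let $K(x,y)\geq0$ be a kernel on a space $Z$ that has mean one in each variable and vanishes unless $\operatorname{dist}(x,y)\ll\rho$. Let $Z_\rho\subset Z$ have complement of measure $O(\rho)$. Then for every probability measure $\mu$,
\begin{equation}\label{eq:smooth}
\Delta(\mu)\ll\rho+\int_{Z_\rho}\Big|\int \big(K(x,y)-1\big)\,d\mu(x)\Big|\,d\vol(y).
\end{equation}
Indeed, $\phi(y)=\int K(x,y)\,d\mu(x)$ is a probability density. Replacing $\mu$ by $\phi\,d\vol$ changes the integral of a $1$-Lipschitz function by $O(\rho)$. Moreover
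\[
\int|\phi-1|=2\int(1-\phi)_+\le2\int_{Z_\rho}|\phi-1|+O(\rho).
\]

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:aes} assuming Theorem \ref{thm:product}]
The set $\cR_D^+$ maps to $Z=\cX_2^4\times(\mathbb S^2)^2$, and $\mathcal J_D$ is the image of this under the double cover. So it suffices to bound $\Delta$ on $Z$. We list the factors of $Z$ so that $[\Lambda]$ and $[\Lambda^\perp]$ come first.

Let $\rho=M^{-1/221}$. On $\mathbb S^2$ and $\mathbb H^2$ take smooth radial bump kernels of radius $\rho$. On $\cX_2$ sum the latter over $\PGL_2(\Z)$. Normalize these kernels to have mean one, and let $K=k_1\cdots k_6$ be their product over the factors of $Z$. Let $Z_\rho$ be the set where all four heights are at most $1/\rho$.

For $y\in Z_\rho$, only boundedly many terms of the sum over $\PGL_2(\Z)$ contribute at any point. Hence each $k_j(\cdot,y)$ and each $k_j(\cdot,y)-1$ is $O(\rho^{-2})$ times an $M$-smooth function. In the identity
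\[
K-1=\sum_{j=1}^6(k_j-1)\prod_{i>j}k_i,
\]
the first two terms are of type (a) and the others are of type (b). By \eqref{eq:smooth} and Theorem \ref{thm:product},
\[
\sum_D\Delta(\mathcal J_D)\ll Y\rho+Y\rho^{-12}M^{-1/17}\ll YX^{-\kappa/221}.
\]
The proof for $\mathcal A_D$ is the same, with two factors in place of six.
\end{proof}

\section{Counting bases, and Hecke operators}\label{sec:count}

\subsection{Bases in thin shells}
Let $n\in\{3,4\}$. For a pair $w=(w_1,w_2)\in\R^{n\times2}$ of independent vectors, let $D(w)$ be the Gram determinant and put
\[
z(w)=\frac{\langle w_1,w_2\rangle+i\sqrt{D(w)}}{|w_1|^2}\in\mathbb H^2.
\]
For $n=3$ we also put $v(w)=w_1\times w_2$ and $\hat v=v/|v|$. Lebesgue measure on $\R^{n\times2}$ is homogeneous and invariant under $\mathrm{SO}(n)\times\SL_2(\R)$. So its image under $(D,z)$ is a constant multiple of $D^{n/2-1}dD$ times hyperbolic measure. For $n=3$, the direction $\hat v$ is uniform and independent of $(D,z)$.

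Fix a smooth $\omega:\R\to[0,1]$ that equals $1$ on $[0,1]$ and is supported in $[-\frac12,2]$. Let $\psi:\mathbb H^2\to[0,1]$ be smooth, with Euclidean derivatives bounded independently of $M$. We choose it equal to $1$ for $|x|\le\frac12$, $\frac{\sqrt3}2\le y\le M$, and supported in $|x|\le1$, $\frac12\le y\le2M$. Its support meets only boundedly many fundamental domains, so
\begin{equation}\label{eq:psi}
\int_{\mathbb H^2}\psi|f|\ll\|f\|_{L^1(\cX_2)}
\end{equation}
for every function $f$ on $\cX_2$. Put
\[
\Omega(w)=\psi(z(w))\,\omega\Big(\frac{D(w)-X}{Y}\Big).
\]

\begin{proposition}[Counting under congruence conditions]\label{prop:count}
There is an absolute constant $C$ with the following property. Let $X^{1/2}\le Y\le X$, $2\le M\le X^{1/C}$ and $q\le(2M)^8$. Let $\Phi(w)$ be a product of at most eight $M$-smooth functions of $z(w)$ or, if $n=3$, of $\hat v(w)$. Then for every $c\in(\Z/q\Z)^{n\times2}$,
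\[
\sum_{w\equiv c\bmod q}\Omega(w)\Phi(w)=q^{-2n}\int\Omega\Phi\,dw+O\Big(M^CX^{n/2-1+\eps}\,Y\big(X^{1/2}/Y\big)^{1/2}\Big).
\]
\end{proposition}

\begin{proof}
Let $R=X^{1/4}$, and write $A\lesssim B$ for $A\ll M^{O(1)}X^\eps B$. On the support of $\Omega$ we have $R\lesssim|w_i|\lesssim R$. There the derivatives of $\psi(z(w))\Phi(w)$ of order $j$ are $\ll_j(M^{O(1)}/R)^j$.

Fix $w_1$ and let $G(w_2)=\Omega(w)\Phi(w)$. Write $w_2=tw_1/|w_1|+y$ with $y\perp w_1$, so that $D(w)=|w_1|^2|y|^2$. On the support of $G$ we have $|t|\lesssim R$, and $|y|$ lies in an interval of length $\lesssim Y/R^3$. The support therefore has volume $\lesssim V$, where $V=YR^{n-4}$. By Poisson summation,
\[
\sum_{w_2\equiv c_2}G(w_2)=q^{-n}\sum_{k\in\Z^n}e^{2\pi i\langle k,c_2\rangle/q}\,\widehat G(k/q).
\]

\emph{The term $k=0$.} Write $\widehat G(0)$ as an integral in the coordinates $t$, $D$ and $y/|y|$. The factor $\omega$ then no longer depends on $w_1$. It follows that $\widehat G(0)$ is a function of $w_1$ with gradient $\lesssim V/R$. Replacing the sum over $w_1$ by an integral gives the main term, with an error $\lesssim VR^{n-1}=R^{2n-5}Y$.

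\emph{The terms $k\ne0$.} The derivatives of $G$ of order $j$ are $\ll_j(M^{O(1)}R^3/Y)^j$. In the direction of $w_1$ they are $\ll_j(M^{O(1)}/R)^j$, since $D(w)$ is constant in that direction. By repeated integration by parts we may restrict, with negligible error, to
\begin{equation}\label{eq:k}
0<|k|\le K,\qquad|\langle k,w_1\rangle|\lesssim1,
\end{equation}
for some $K\lesssim R^3/Y\le R$.

For such $k$, and $C$ large, the component of $k$ orthogonal to $w_1$ has length at least $|k|/2$. Integrate first over the $(n-2)$-dimensional spheres on which $t$ and $|y|$ are constant. The factor $\omega$ is constant on them, and stationary phase gives
\[
|\widehat G(k/q)|\lesssim V(R|k|)^{-(n-2)/2}.
\]

Next fix $k$ and count the $w_1$ that satisfy \eqref{eq:k}. Say $k_n$ is a coordinate of $k$ of largest modulus. The integer $\langle k,w_1\rangle$ takes $\lesssim1$ values. For each value, $w_1$ is determined by its first $n-1$ coordinates. These lie in a coset of a lattice that has index $|k_n|/\gcd(k)$ in $\Z^{n-1}$ and contains $k_n\Z^{n-1}$. Since $|k_n|\lesssim R$, there are $\lesssim R^{n-1}\gcd(k)/|k|$ such $w_1$.

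As $n\ge3$, we have
\[
\sum_{0<|k|\le K}\gcd(k)|k|^{-n/2}\ll\sum_{g\geq1}g^{1-n/2}(K/g)^{n/2}\ll K^{n/2}.
\]
So the terms with $k\ne0$ contribute
\[
\lesssim VR^{n/2}(R^3/Y)^{n/2}=R^{2n-4}Y(R^2/Y)^{n/2}.
\]
Because $R^2\le Y\le R^4$, both errors are $\lesssim R^{2n-4}Y(R^2/Y)^{1/2}$.
\end{proof}

\subsection{Hecke operators}
For $p\equiv1\bmod4$, let $T_ph(x)$ be the average of $h(\pi^{-1}x\pi)$ over the primary $\pi$ of norm $p$. By Lubotzky, Phillips and Sarnak \cite{LPS}, for $h\in L^2(\mathbb S^2)$,
\begin{equation}\label{eq:LPS}
\big\|T_ph-\textstyle\int h\big\|_2\le2p^{-1/2}\|h\|_2 .
\end{equation}

Let $\cX(N)$ be the space of similarity classes of pairs of planar lattices $\Lambda'\subset\Lambda$ with $\Lambda/\Lambda'$ cyclic of order $N$. It is the quotient of $\Gamma_0(N)\backslash\mathbb H^2$ by a reflection, and $\cX(1)=\cX_2$. For $\ell\in\{p,p^2\}$ with $p\nmid N$, let $T_\ell G(\Lambda,\Lambda')$ be the average of $G(\Gamma,\Gamma\cap\Lambda')$ over the $\Gamma\subset\Lambda$ with $\Lambda/\Gamma$ cyclic of order $\ell$. The known bounds towards the Ramanujan conjecture \cite{KS}, together with the relation $(p+1)T_p^2=pT_{p^2}+1$, give
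\begin{equation}\label{eq:gap}
\big\|T_\ell G-\textstyle\int G\big\|_2\ll p^{-1/4}\|G\|_2
\end{equation}
with an absolute implied constant.

\begin{lemma}[Decay on boxes]\label{lem:box}
Let $f$ be a function of mean zero on $\cX_2$ with $|f|\le1$. For $i\in\{1,2,3\}$ and $e\in\{0,1\}$, let $\ell_{i,e}$ be pairwise coprime, each a prime $\ge M$ or the square of one. Let $\mathcal H(\Lambda)$ be the average of
\[
\prod_{e_1,e_2,e_3\in\{0,1\}}f(\Gamma_{1,e_1}\cap\Gamma_{2,e_2}\cap\Gamma_{3,e_3})
\]
over all choices of $\Gamma_{i,e}\subset\Lambda$ with $\Lambda/\Gamma_{i,e}$ cyclic of order $\ell_{i,e}$. Then $\|\mathcal H\|_1\ll M^{-1/2}$.
\end{lemma}

\begin{proof}
For $0\le s\le3$, let $G_s$ be the analogous product formed with the indices $i\le s$ only, so that $G_0=f$. By the Chinese remainder theorem, $G_s$ is a function on $\cX(N_s)$, where $N_s=\prod_{i\le s}\ell_{i,0}\ell_{i,1}$. Averaging $G_s$ over $\Gamma_{s,0}$ and $\Gamma_{s,1}$ gives the function
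\[
T_{\ell_{s,0}}G_{s-1}\cdot T_{\ell_{s,1}}G_{s-1}
\]
on $\cX(N_{s-1})$. By \eqref{eq:gap} its $L^1$-norm is $\ll(|\int G_{s-1}|+M^{-1/4})^2$, and this norm bounds $|\int G_s|$. Starting from $\int G_0=0$, we find that the norm is $\ll M^{-1/2}$ for $s=1,2,3$. For $s=3$ it also bounds $\|\mathcal H\|_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:product}}\label{sec:proof}

\subsection{Preparations}
We may assume that $X$ is large. Let $I=[X,X+Y]$, and let $\cP$ be the set of primes $p\equiv1\bmod4$ in $[M,2M]$, so that $|\cP|\asymp M/\log M$. Let $\cN_D$ be the set of split primes $(p,\nu)$ for $D$ with $p\in\cP$. Then $|\cN_D|\le2|\cP|$.

The number of $\nu$ that go with a given $p$ is a function of $D\bmod p$ with mean $1-1/p$. These functions are independent for different $p$. We will have $M^3\le Y$, so
\[
\sum_{D\in I}\Big(|\cN_D|-\sum_{p\in\cP}(1-1/p)\Big)^2\ll Y|\cP|+|\cP|^2M^2\ll Y|\cP| .
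\]
Call $D$ \emph{good} if $|\cN_D|\ge|\cP|/2$. Only $O(Y/|\cP|)$ integers in $I$ are not good, and we discard them.

We take $\kappa$ to be a sufficiently small absolute multiple of $2\theta-1$. Then Proposition \ref{prop:count} may be summed over all residue classes, in the following form. Let $q\le(2M)^8$. For each class $c\bmod q$, let $\Phi_c$ be a sum of boundedly many functions as in that proposition. Then
\begin{equation}\label{eq:family}
\sum_{w\in\Z^{n\times2}}\Omega(w)\Phi_{w\bmod q}(w)=\int\Omega(w)\,\E_c\Phi_c(w)\,dw+O\big(X^{n/2-1}Y/M\big).
\end{equation}
This remains true with $(X,Y)$ replaced by $(X/g^2,Y/g^2)$ for any $1\le g<M$, while $M$ is kept fixed. By \eqref{eq:psi} it implies $\sum_w\Omega(w)\ll X^{n/2-1}Y$.

An integral $w$ spans a binary lattice $\Lambda(w)$, with $J$ given by \eqref{eq:J}. We do not require $\Lambda(w)$ to be primitive in $\Z^n$. We have $\Lambda(w)[\fp^j]=w\Gamma$, where
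\[
\Gamma=\{x\in\Z^2:J_wx\equiv\tilde\nu x\bmod p^j\}
\]
depends only on $\nu$ and on $w\bmod p^j$. For a fixed sublattice $\Gamma\subset\Z^2$, the shape of $w\Gamma$ is the image of $z(w)$ under an isometry of $\mathbb H^2$. So if $f$ is $M$-smooth, then $f(w\Gamma)$ is an $M$-smooth function of $z(w)$.

For $\gamma\in\SL_2(\Z/p^j\Z)$ we have $D(w\gamma)\equiv D(w)$ and $J_{w\gamma}\equiv\gamma^{-1}J_w\gamma$. Hence:
\begin{equation}\label{eq:equivariance}
\text{replacing $w$ by $w\gamma$ replaces $\Gamma$ by $\gamma^{-1}\Gamma$.}
\end{equation}
This action is transitive on the sublattices of $\Z^2$ with cyclic quotient of order $p^j$.

Finally we record the amplification step. Suppose that $S_\fp$, for $\fp\in\cN_D$, are permutations of a finite set. Let $u$ and $G$ be real functions on that set, with $|u|\le1$ and $u\circ S_\fp=u$ for all $\fp$. Then $\E(uG)=\E(u\,\E_\fp G\circ S_\fp)$, and so
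\begin{equation}\label{eq:CS}
\big(\E\,uG\big)^2\le\E\big(\E_{\fp}\,G\circ S_\fp\big)^2 .
\end{equation}

\subsection{The accidental CM points}
Let $U(a)=h(a/|a|)f(\Lambda_a)$, where $h$ and $f$ are $M$-smooth and one of them has mean zero. Put
\[
E(a)=\sum_{\fp\in\cN_{|a|^2}}U(t_\fp a).
\]

\begin{proposition}\label{prop:accidental}
We have $\displaystyle\sum_{a\in\Z^3,\ |a|^2\in I}E(a)^2\ll X^{1/2+\eps}YM^{3/2}$.
\end{proposition}

\begin{proof}
Trivially $E(a)^2\ll M^2$. For each $D\in I$, there are $\ll X^{1/2+\eps}/M$ vectors $a\in\cS_D$ with $\gcd(a)\ge M$ or $\hgt(\Lambda_a)>M$. This follows from $|\cS_{D/g^2}|\ll X^{1/2+\eps}/g$ and Lemma \ref{lem:cusp}. These vectors contribute $\ll X^{1/2+\eps}YM$.

Every other vector is $a=ga'$ with $a'$ primitive and $g<M$. No prime in $\cP$ divides $g$, and $t_{(p,\nu)}a=g\,t_{(p,\nu/g)}a'$. Hence $E(a)=E(a')$. Fix $g$, put $(X',Y')=(X/g^2,Y/g^2)$, and define $\Omega$ with these parameters.

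The lattice $\Lambda_{a'}$ has a basis $w$ with $v(w)=a'$ and with $z(w)$ in the standard fundamental domain. Then $\Omega(w)=1$, and $J_w$ is the matrix of $x\mapsto a'\times x$. By Proposition \ref{prop:motion}(iii), $E(a')$ equals
\[
\widetilde E(w)=\sum_{\fp\in\cN_{D(w)}}h\big(\pi^{-1}\hat v(w)\pi\big)\,f\big(\Lambda(w)[\fp^2]\big),
\]
where $\pi$ is attached to $v(w)$ and $\fp$ by \eqref{eq:pi}. This expression makes sense for all integral $w$ with $D(w)>0$. By positivity, the vectors with $\gcd(a)=g$ contribute at most $\sum_w\Omega(w)\widetilde E(w)^2$.

Expand the square as a sum over $p,p'\in\cP$. The terms with $p=p'$ contribute $\ll MX'^{1/2}Y'$. For $p\ne p'$ we apply \eqref{eq:family} with $q=(pp')^2$, and we must compute the average over residue classes.

Fix $\nu$ and consider the classes $w\bmod p^2$ with $D(w)\equiv-\nu^2\bmod p$. Each determines a pair $(\pi\cO,\Gamma)$. Two groups act on these classes.
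\begin{itemize}
\item The group $\SL_2(\Z/p^2\Z)$ fixes $v(w)$ and hence $\pi\cO$. By \eqref{eq:equivariance} it permutes the $\Gamma$ transitively.
\item The group $(\cO/p^2\cO)^\times$ acts by conjugation on $w_1$ and $w_2$. It fixes the Gram matrix and hence $\Gamma$. It conjugates $v(w)=\frac12(w_1w_2-w_2w_1)$, and so it permutes the ideals $\pi\cO$ transitively.
\end{itemize}
Thus the pair is uniformly distributed. The same holds at $p'$, independently. The average over residue classes is therefore
\[
\sigma\cdot T_ph(\hat v)\,T_{p'}h(\hat v)\cdot T_{p^2}f(z)\,T_{p'^2}f(z),
\]
where $\sigma\in[0,4]$ is the mean number of pairs of roots. By \eqref{eq:psi}, its integral against $\Omega$ is
\[
\ll X'^{1/2}Y'\,\|T_ph\|_2\|T_{p'}h\|_2\|T_{p^2}f\|_2\|T_{p'^2}f\|_2\ll X'^{1/2}Y'M^{-1/2}.
\]
The last step uses \eqref{eq:LPS} if $h$ has mean zero, and \eqref{eq:gap} if $f$ has mean zero.

Summing over $p$ and $p'$ gives $\ll g^{-3}X^{1/2}YM^{3/2}$. It remains to sum over $g$.
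\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product} in case (b)]
After exchanging $a_1$ and $a_2$ if necessary, we may assume that $h_1$ or $f_3$ has mean zero. Take $U=U_1$, and apply \eqref{eq:CS} with $S_\fp=\mathsf A_\fp$ and $u=U_2(a_2)$. Each $a_1$ occurs in at most $|\cS_D|$ elements of $\cR_D^+$. So for good $D\in\mathbb D$,
\[
\big(\E_{\cR_D^+}F\big)^2\le\frac{|\cS_D|}{|\cN_D|^2\,|\cR_D^+|}\sum_{a\in\cS_D}E(a)^2\ll\frac{X^\eps}{M^2X^{1/2}}\sum_{a\in\cS_D}E(a)^2 .
\]
By Proposition \ref{prop:accidental}, the sum over good $D$ is $\ll X^\eps YM^{-1/2}$. The Cauchy--Schwarz inequality now gives the claim.

The last assertion of Theorem \ref{thm:product} follows in the same way. We apply \eqref{eq:CS} with $u=1$ to the permutations $t_\fp$ of the primitive vectors in $\cS_D$.
\end{proof}

\subsection{The geometric CM points}
\begin{proof}[Proof of Theorem \ref{thm:product} in case (a)]
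After replacing $a_2$ by $-a_2$ if necessary, we may assume that $f_1$ has mean zero. Let $D\in\mathbb D\cap I$ be good. We remove the other factors of $F$ one at a time.

By Proposition \ref{prop:motion}, the permutation $\mathsf A_\fr\mathsf B_\fr$ fixes the shape of $\Lambda^\perp$ and replaces $\Lambda$ by $\tau_\fr^2\Lambda$. So \eqref{eq:CS} with $u=f_2(\Lambda^\perp)$ gives
\[
(\E F)^2\le\E_{\fr_0,\fr_1}\E\Big(U_1'(a_1)U_2'(a_2)\prod_{k=0}^1f_1(\tau_{\fr_k}^2\Lambda)\Big).
\]
Here $U_1'$ and $U_2'$ depend on $\fr_0,\fr_1$ and are bounded by $1$. Square again, and apply \eqref{eq:CS} to each inner average with the permutations $\mathsf B_\fq$. This removes the function of $a_1$. Square a third time and use the permutations $\mathsf A_\fp$. This removes the function of $a_2$. We arrive at
\begin{equation}\label{eq:eight}
\big(\E_{\cR_D^+}F\big)^8\le|\cN_D|^{-6}\,\E_{\cR_D^+}\mathcal Q(\Lambda),
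\end{equation}
where, for any binary lattice $\Lambda$ of discriminant $D$,
\[
\mathcal Q(\Lambda)=\sum_{\fq_0,\fq_1,\fr_0,\fr_1\in\cN_D}\Big(\sum_{\fp\in\cN_D}\ \prod_{j,k\in\{0,1\}}f_1\big(\tau_{\fr_k}^2\tau_{\fq_j}\tau_\fp\Lambda\big)\Big)^2 .
\]
Note that $0\le\mathcal Q\ll M^6$.

We now sum $\mathcal Q(\Lambda)$ over all elements of $\cR_D^+$ and all $D\in I$. By Lemma \ref{lem:cusp}, those with $\hgt(\Lambda)>M$ contribute $\ll X^{1+\eps}YM^5$. For each of the others, $\Lambda$ has a basis $w\in\Z^{4\times2}$ that induces $J$ and satisfies $\Omega(w)=1$. This basis determines $(a_1,a_2)$. By positivity, these elements contribute at most
\[
\sum_{w\in\Z^{4\times2}}\Omega(w)\mathcal Q(\Lambda(w)).
\]

Expand the square in $\mathcal Q$. This gives a sum over six primes $p_0,p_1,q_0,q_1,r_0,r_1\in\cP$ and their roots. The terms in which two of the primes coincide contribute $\ll XYM^5$.

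Suppose the six primes are distinct, and let $q=p_0p_1q_0q_1r_0^2r_1^2$. The eight lattices that occur are, up to scaling,
\[
\Lambda(w)[\fp_i]\cap\Lambda(w)[\fq_j]\cap\Lambda(w)[\fr_k^2],\qquad i,j,k\in\{0,1\}.
\]
So \eqref{eq:family} applies with modulus $q$. Fix the six roots. The classes $w\bmod q$ that admit these roots form a set invariant under $\SL_2(\Z/q\Z)$. By \eqref{eq:equivariance} and the Chinese remainder theorem, the six sublattices of $\Z^2$ attached to such a class are uniform and independent. The average over residue classes is therefore $\sigma\mathcal H(z)$. Here $\sigma\in[0,64]$, and $\mathcal H$ is the function of Lemma \ref{lem:box} for $f=f_1$. By that lemma and \eqref{eq:psi}, these six primes contribute $\ll XYM^{-1/2}$.

Altogether the sum of $\mathcal Q(\Lambda)$ is $\ll X^{1+\eps}YM^{6-1/2}$. Since $|\cR_D^+|\gg X^{1-\eps}$ and $|\cN_D|\gg MX^{-\eps}$ for good $D$, inequality \eqref{eq:eight} gives
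\[
\sum_{D\text{ good}}\big(\E_{\cR_D^+}F\big)^8\ll X^\eps YM^{-1/2}.
\]
By H\"older's inequality, the sum of the absolute values is $\ll X^\eps YM^{-1/16}\ll YM^{-1/17}$.
\end{proof}

\section{Fields of higher degree}\label{sec:degree}

In this section we prove Theorem \ref{thm:degree}. Implied constants may depend on $d$ and $\mathcal K$. We put $M=T^\kappa$, where $\kappa>0$ is small in terms of $d$.

\subsection{The packets}
Let $G=\PGL_d(\R)$ with a right-invariant Riemannian metric, so that $\mathcal L_d=G/\PGL_d(\Z)$. Let $A\subset G$ be the diagonal group, with a fixed Haar measure. For a real matrix $B$ with distinct real eigenvalues, choose $g_B$ so that $g_BBg_B^{-1}$ is diagonal with increasing entries. The coset $Ag_B$ does not depend on this choice, and it is unchanged when $B$ is multiplied by a positive scalar.

Let $\tilde\mu_Q$ be the sum of the orbit measures that define $\mu_Q$, before normalization. Unfolding gives, for $\chi\ge0$ on $G$,
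\begin{equation}\label{eq:unfold}
\int\sum_{\gamma\in\PGL_d(\Z)}\chi(g\gamma)\,d\tilde\mu_Q(g)=\sum_B\int_A\chi(ag_B)\,da,
\end{equation}
where $B$ runs over the integer matrices with characteristic polynomial $Q$.

Let $\mathfrak o=\Z[t]/(Q)$, with field of fractions $K$. The invertible ideal classes of $\mathfrak o$ give orbits of total volume $\asymp h_{\mathfrak o}R_{\mathfrak o}$, the class number times the regulator. The class number formula for orders gives
\[
h_{\mathfrak o}R_{\mathfrak o}=h_KR_K[\widehat{\mathfrak o}_K^\times:\widehat{\mathfrak o}^\times]\gg h_KR_K[\mathfrak o_K:\mathfrak o]^{1-\eps}.
\]
For $Q\in\mathcal F_T$ we have $\operatorname{disc}Q\asymp T^{d(d-1)}$. So the Brauer--Siegel theorem yields
\begin{equation}\label{eq:mass}
\tilde\mu_Q(\mathcal L_d)\gg T^{d(d-1)/2-\eps}.
\end{equation}

For $x\in\mathcal L_d$, let $\hgt(x)$ be the largest ratio of two consecutive successive minima. The next lemma uses Bhargava's averaging method \cite{Bh}.

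\begin{lemma}[Non-escape of mass on average]\label{lem:cuspd}
We have $\sum_{Q\in\mathcal F_T}\tilde\mu_Q\{\hgt>M\}\ll T^{d^2}/M$.
\end{lemma}

\begin{proof}
Convolve $\sum_Q\tilde\mu_Q$ on the left with a fixed bump function on $G$. This changes heights by bounded factors. By \eqref{eq:unfold}, the density of the resulting measure at $g\Z^d$ is bounded by a constant times the number of integer matrices $B$ that have irreducible characteristic polynomial and satisfy $\|gBg^{-1}\|\ll T$.

Take $g=k\operatorname{diag}(s_1,\dots,s_d)u$ in a Siegel set. Thus $k$ is orthogonal, $u$ is bounded and upper unipotent, and $s_i\ll s_{i+1}$. The $s_i$ are comparable to the successive minima. The condition on $B$ gives $|B_{ij}|\ll Ts_j/s_i$. By irreducibility, for each $l<d$ some entry $B_{ij}$ with $j\le l<i$ is non-zero. Hence $s_l/s_{l+1}\gg1/T$ for all $l$.

The number of such $B$ is $\ll T^{d^2}\prod_{j<i}\max(1,s_i/(Ts_j))$. Haar measure has density $\prod_{j<i}s_j/s_i$ with respect to $dk\,d^\times s\,du$. The product of these two quantities is
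\[
\ll T^{d^2}\prod_{j<i}\max(s_j/s_i,1/T)\ll T^{d^2}\prod_{l<d}s_l/s_{l+1}.
\]
Integrating over the region where some $s_l/s_{l+1}\ll1/M$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:degree}}
Let $\cP$ now be the set of all primes in $[M,2M]$. Let $\cN_Q$ be the set of pairs $\fp=(p,\nu)$ with $p\in\cP$ and $\nu$ a simple root of $Q$ modulo $p$. A monic polynomial of degree $d$ over $\mathbb F_p$ has on average $1-1/p$ simple roots. We repeat the variance computation of Section \ref{sec:proof} in a box of coefficients containing $\mathcal F_T$. It shows that $|\cN_Q|\ge|\cP|/2$ for all but $O(T^{d(d+1)/2}/|\cP|)$ polynomials $Q\in\mathcal F_T$. We call these $Q$ good.

For $\fp\in\cN_Q$ the ideal $(p,t-\nu)$ of $\mathfrak o$ is invertible, by Hensel's lemma. Multiplication by this ideal is thus a bijection $\tau_\fp$ of the support of $\mu_Q$. It commutes with $A$, so it preserves $\mu_Q$. Explicitly, it sends $ag_B\Z^d$ to $ag_B\Gamma_\fp(B)$, where
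\[
\Gamma_\fp(B)=p\Z^d+(B-\nu)\Z^d
\]
has index $p$ in $\Z^d$ and depends only on $\nu$ and $B\bmod p$.

Let $f$ be $1$-Lipschitz and of mean zero on $\mathcal L_d$, with $|f|\le1$. Put $E=\sum_{\fp\in\cN_Q}f\circ\tau_\fp$. We claim that
\begin{equation}\label{eq:claim}
\sum_{Q\in\mathcal F_T}\int E^2\,d\tilde\mu_Q\ll T^{d^2}M^{3/2}.
\end{equation}
By Lemma \ref{lem:cuspd}, the points of height $>M$ contribute $\ll T^{d^2}M$.

For the remaining points we construct a cutoff $\chi$ on $G$. Choose, inside the Siegel set, a fundamental domain for the lattices of height at most a large constant times $M$. Convolve its indicator function on the left with a fixed bump function of integral one. Then $\chi$ has bounded Lipschitz constant and is supported where $\|g\|\|g^{-1}\|\le M^{O(1)}$. Moreover $\sum_\gamma\chi(g\gamma)\le1$, with equality if $\hgt(g\Z^d)\le M$.

Let $\omega\ge1_{\mathcal K}$ be a compactly supported Lipschitz function on the polynomials with distinct real roots. Write $\omega(B)$ for its value at the characteristic polynomial of $B$. By \eqref{eq:unfold} and positivity, the points of height $\le M$ contribute at most
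\[
\sum_{B\in\operatorname{Mat}_d(\Z)}\omega(B/T)\int_A\chi(ag_B)\Big(\sum_\fp f\big(ag_B\Gamma_\fp(B)\big)\Big)^2da .
\]
Here $\fp$ runs over the simple eigenvalues of $B$ modulo the primes in $\cP$, and we have added the matrices with reducible characteristic polynomial.

For fixed sublattices $\Gamma,\Gamma'\subset\Z^d$ consider the function
\[
W(B)=\omega(B)\int_A\chi(ag_B)f(ag_B\Gamma)f(ag_B\Gamma')\,da .
\]
Near its support the eigenvalues of $B$ are bounded and uniformly separated. We may also choose $g_B$ there with $\|g_B\|\|g_B^{-1}\|\le M^{O(1)}$. It follows that $W$ is supported in $\|B\|\le M^{O(1)}$ and has Lipschitz constant $M^{O(1)}$. Comparing a sum with an integral, we get for each class $c\bmod pp'$
\[
\sum_{B\equiv c}W(B/T)=\Big(\frac T{pp'}\Big)^{d^2}\int W(B)\,dB+O\big(M^{O(1)}T^{d^2-1}\big).
\]
By Weyl's integration formula,
\[
\int W(B)\,dB=C_\omega\int_G\chi(g)f(g\Gamma)f(g\Gamma')\,dg
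\]
for a constant $C_\omega$. The error term, summed over all classes, is $\ll T^{d^2}/M$ when $\kappa$ is small.

Now expand the square. The terms with $p=p'$ contribute $\ll T^{d^2}M$, by the same formula with $f=1$. Let $p\ne p'$. Conjugation by $\GL_d(\Z/pp'\Z)$ preserves the characteristic polynomial of $c$. It also permutes the pairs of sublattices of indices $p$ and $p'$ transitively. Hence the primes $p,p'$ contribute
\[
\ll T^{d^2}\big(\|T_pf\|_2\|T_{p'}f\|_2+1/M\big),
\]
where $T_p$ averages over the sublattices of index $p$. By Clozel, Oh and Ullmo \cite{COU}, $T_p$ has norm $\ll p^{-1/4}$ on the functions of mean zero in $L^2(\mathcal L_d)$. This proves \eqref{eq:claim}.

By invariance and Cauchy--Schwarz, $(\int f\,d\mu_Q)^2\le|\cN_Q|^{-2}\int E^2\,d\mu_Q$. We sum this over good $Q$, using \eqref{eq:mass} and \eqref{eq:claim}, and bound the other $Q$ trivially. Another application of Cauchy--Schwarz gives
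\[
\sum_{Q\in\mathcal F_T}\Big|\int f\,d\mu_Q\Big|\ll T^{d(d+1)/2+\eps}M^{-1/4}.
\]

Finally we apply \eqref{eq:smooth}. Let $K$ be the kernel of convolution with a smooth symmetric bump function of radius $\rho$ on $G$, and let $Z_\rho=\{\hgt\le1/\rho\}$. The complement of $Z_\rho$ has measure $O(\rho)$. For $y\in Z_\rho$, the function $K(\cdot,y)-1$ is $\rho^{-O(1)}$ times a function $f$ as above. Taking $\rho=M^{-c}$, with $c>0$ small in terms of $d$, completes the proof. \qed

\end{document}
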